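\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\N}{\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Failure of weak--strong uniqueness for the Boussinesq--Navier--Stokes System with no diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a solution of the unforced Boussinesq--Navier--Stokes system with no diffusion which starts from rest, has a $C^1$ velocity, and from which another Leray--Hopf solution branches off at every instant. This is done for every viscosity $(-\Delta)^\alpha$ with $0<\alpha<1$ in two dimensions, and $0<\alpha\le1$ in three. The initial temperature is in $W^{1,p}$ for all $p<d/(2\alpha)$, and we show that this exponent is sharp. In the whole supercritical range $\alpha<\frac12$ the temperature is H\"older continuous.
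\end{abstract}

\section{Introduction}
We are concerned with the uniqueness of finite energy solutions of the Cauchy problem
\begin{equation}\label{eq}
\left\{\begin{array}{rcll}
u_t+u\cdot\nabla u+\Lambda^{2\alpha}u+\nabla\pi&=&\theta e_d,& (t,x)\in\R_+\times\R^d,\\
\nabla\cdot u&=&0,\\
\theta_t+u\cdot\nabla\theta&=&0,\\
(u,\theta)|_{t=0}&=&(u_0,\theta_0).
\end{array}\right.
\end{equation}
The unknowns are the velocity $u$, the pressure $\pi$ and the temperature $\theta$. The vector $e_d$ points upwards, and $\Lambda^{2\alpha}$ has symbol $|\xi|^{2\alpha}$. We assume throughout that
\[ d=2,\quad 0<\alpha<1,\qquad\text{or}\qquad d=3,\quad 0<\alpha\le1. \]

In the plane, enough viscosity gives uniqueness even for rough temperatures. For $\alpha=1$, Danchin and Paicu \cite{DP} proved it for all data in $L^2\times L^2$. For $\alpha\in(\frac12,1)$, Khor and Xu \cite{KX} obtained unique global solutions for regular $u_0$ and $\theta_0\in L^1\cap L^\infty$, and used them to extend the theory of temperature patches in \cite{GG}. For $\alpha=\frac12$, Hmidi, Keraani and Rousset \cite{HKR} treated $\theta_0\in L^2\cap B^0_{\infty,1}$. In both \cite{KX} and \cite{HKR}, the main task is to bound the velocity in a Lipschitz norm, after which uniqueness follows from a stability estimate. Related results for the system without inertia are in \cite{Cobb} and \cite{MS}.

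In the other direction, Leray--Hopf solutions of the Navier--Stokes equations need not be unique. Following Jia--\v Sver\'ak \cite{JS} and Vishik \cite{V}, this was proved with a singular force in \cite{ABC}, \cite{AC} and \cite{KMS}. Unforced examples in three dimensions are given in \cite{CDD} for small $\alpha$, and in \cite{HWY} and \cite{HQSZ} for $\alpha=1$. For weak solutions of the Boussinesq equations in larger classes, see \cite{CY}. In the Navier--Stokes examples every solution involved must be singular, because a Lipschitz solution is unique among Leray--Hopf solutions.

We show that this weak--strong principle is false for \eqref{eq}, and we find the exact Sobolev exponent of the temperature at which it is restored. Solutions are understood as follows.

\begin{defn}\label{def}
A \emph{Leray--Hopf solution} is a distributional solution $u\in L^\infty_tL^2\cap L^2_t\dot H^\alpha$, $\theta\in L^\infty_tL^2$ of \eqref{eq}, weakly continuous in $L^2$, such that for all $t$ we have $\|\theta(t)\|_{L^2}\le\|\theta_0\|_{L^2}$ and
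\[ \tfrac12\|u(t)\|_{L^2}^2+\int_0^t\|u\|_{\dot H^\alpha}^2\le\tfrac12\|u_0\|_{L^2}^2+\int_0^t\!\!\int\theta u_d . \]
It is \emph{strong} if $u\in L^\infty_tW^{1,\infty}$. It is \emph{admissible} if $\theta(t,x)$ is the mean of a probability measure $\nu_{t,x}$ on $\R$ such that, for each $0\le\Phi\in C_c(\R)$, the function $\int\Phi\dd\nu_{t,x}$ is a weak solution of the transport equation with datum $\Phi(\theta_0)$, and has integral at most $\int\Phi(\theta_0)\dd x$.
\end{defn}

Strong solutions are admissible, with $\nu=\delta_\theta$, and so are all limits of Leray's approximations. For $\alpha=1$ admissibility is automatic by \cite{DL}. Our main result is the following.

\begin{thm}\label{main}
There is a compactly supported temperature
\[ \theta_0\in\bigcap_{1\le p<d/(2\alpha)}W^{1,p}(\R^d) \]
such that \eqref{eq} with $u_0=0$ has these two properties.
\begin{enumerate}
\item It has a strong solution $(U,\Theta)$ on $[0,1]$, with $U\in L^\infty_tC^1$.
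\item For \emph{every} $t_0\in[0,1)$ it has an admissible Leray--Hopf solution which equals $(U,\Theta)$ on $[0,t_0]$ and on no longer interval $[0,t_1]$.
\end{enumerate}
For any given $p<d/(2\alpha)$, the norms $\|\theta_0\|_{W^{1,p}}$ and $\|U\|_{L^\infty_tC^1}$ can be made arbitrarily small.
\end{thm}

In particular there is a continuum of solutions. If $\alpha<\frac12$, then $\theta_0\in C^s$ for all $s<1-2\alpha$. Thus, for every viscosity below that of \cite{HKR} and \cite{KX}, uniqueness in the energy class fails for bounded, and even H\"older continuous, temperatures. The range of $p$ cannot be enlarged:

\begin{thm}\label{sharp}
Let $\theta_0\in L^1\cap L^2$ and $\nabla\theta_0\in L^{d/(2\alpha)}$. Then a strong solution of \eqref{eq} coincides with every admissible Leray--Hopf solution having the same data.
\end{thm}

The temperature in Theorem \ref{main} is a sum of thin horizontal layers at widely separated scales. Each layer is Rayleigh--Taylor unstable, and the growth rates tend to infinity. To keep all the layers quiet, we prescribe the stable part of each at $t=0$ and the unstable part at $t=1$. This gives $(U,\Theta)$.

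We then disturb one very small layer. We cannot follow its nonlinear evolution, and we do not need to. Larger scales see the layer only through its first vertical moment, which is the potential energy it has released, and the energy inequality gives this moment a \emph{sign}. The layer therefore excites the next larger one, whatever else it does. The times taken by these steps are summable, so an effect survives when the initial disturbance is sent to zero.

The picture of errors climbing through infinitely many scales in finite time is due to Lorenz \cite{L}. Other cascades have been used for non-uniqueness in \cite{CP}, \cite{HQSZ} and \cite{Choi}. Layers on separated scales, each seeing the earlier ones as a linear flow, are used for blow-up by C\'ordoba and Mart\'inez-Zoroa \cite{CM}. The variational treatment of the instability is in the spirit of \cite{HG}, and the combined use of a weak and a strong norm in that of \cite{BGS}. Our forward--backward energy estimate resembles the monotonicity argument of Lasry and Lions \cite{LL}.

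We leave three questions open. (a) For $\alpha<\frac12$, can $\theta_0$ be a temperature patch? (b) Can the strong solution be an exact hydrostatic equilibrium? (c) How regular are the branching solutions after time $t_0$?

Section \ref{prelim} fixes notation and collects standard facts. Section \ref{RT} studies the linear instability of one layer, and Section \ref{strong} constructs the strong solution. Section \ref{adjoint} gives estimates for the adjoint linearised system, which are used in Section \ref{transfer} to pass from one scale to the next. Theorems \ref{sharp} and \ref{main} are proved in Sections \ref{uniq} and \ref{nonuniq}.

\section{Preliminaries}\label{prelim}
\begin{itemize}
\item We write $x=(x',y)$, $v=(v',v_d)$, and $\nabla'$ for the horizontal gradient. Also $\|\cdot\|_s$ is the $L^s$ norm, $\ip{\cdot,\cdot}$ the $L^2$ pairing, $\PP$ the Leray projector, $\Pi_K$ the projection to frequencies $|\xi|\le K$, and $\Delta_j$, $j\in\mathbb Z$, the homogeneous Littlewood--Paley blocks. See \cite{BCD} for the standard inequalities we use.
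\item A vector field is \emph{symmetric} if each $v_i$ is odd in $x_i$ and even in the other variables. A scalar is symmetric if it is odd in $y$ and even in the other variables. All our velocities and temperatures are symmetric. For such $v$, the matrix $\nabla v(0)$ is diagonal and $|v_i|\le\|\nabla v\|_\infty|x_i|$.
\item We set
\[ q=\frac{2d}{d-2\alpha},\qquad p_*=\frac d\alpha,\qquad \beta=1+\frac d2-\alpha . \]
Then $\dot H^\alpha\hookrightarrow L^q$, $L^{q'}\hookrightarrow\dot H^{-\alpha}$, $\frac1q+\frac1{p_*}=\frac12$ and $\beta>\alpha$.
\item We choose $M$ large, then $\ell_1$ large, and put
\[ \ell_{n+1}=\ell_n^4,\quad \sigma_n=e^{\ell_n},\quad X_n=\sigma_n^M,\quad r_n=e^{-\ell_n^2},\quad A_n=\sigma_nr_n^{1-2\alpha}. \]
Layer $n$ will have thickness $r_n$, length $X_nr_n$, amplitude $A_n$ and growth rate of order $\sigma_n$. We drop the index $n$ when it is fixed. With $o(1)\to0$ as $\ell_n\to\infty$,
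\[ \ell_n=\sigma_n^{o(1)},\qquad r_{n-1}^{-1}=\sigma_n^{o(1)},\qquad X_n=r_n^{-o(1)},\qquad r_{n+1}=e^{-\ell_n^8}. \]
Constants never depend on $n$ or $\ell_1$, and the exponents $C,c>0$ do not depend on $M$ either.
\end{itemize}

\subsection{Three elementary estimates}
\begin{lem}\label{elem}
\begin{enumerate}
\item[(i)] If $\psi$ is odd in $y$, then $\|\psi\|_{L^2(|y|\le R)}\lesssim R^\alpha\|\psi\|_{\dot H^\alpha}$. By duality, $\|F\|_{\dot H^{-\alpha}}\lesssim R^\alpha\|F\|_2$ if $F$ is odd in $y$ and supported in $|y|\le R$.
\item[(ii)] If $F$ has mean zero and is supported in $|x|\le R$, where $R\ge1$, then $v=\Lambda^{-2\alpha}\PP F$ satisfies $\|v\|_2\lesssim R^C\|F\|_2$ and $\||x|\nabla v\|_2\lesssim R^C\|F\|_{H^1}$.
\item[(iii)] If $v,b$ are divergence-free and $v_t+b\cdot\nabla v+\kappa\Lambda^{2\alpha}v+\nabla\pi=F$, then with $\kappa_j=c\kappa2^{2\alpha j}$,
\[ \|\Delta_jv(t)\|_2\lesssim e^{-\kappa_jt}\|\Delta_jv(0)\|_2+\int_0^te^{-\kappa_j(t-s)}\big(\|\Delta_jF\|_2+\|\nabla b\|_\infty\|v\|_2\big)\dd s. \]
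\end{enumerate}
\end{lem}
\begin{proof}
For (i), fix $x'$ and split $\psi$ at vertical frequency $1/R$. Plancherel's theorem handles the high part. The low part is odd, so Bernstein's inequality bounds it by $C|y|R^{\alpha-3/2}\|\psi\|_{\dot H^\alpha_y}$.

For (ii), the Fourier transforms of $v$ and $x\otimes\nabla v$ are $O(R^C|\xi|^{1-2\alpha}\|F\|_2)$ on $|\xi|\le1$. This is square integrable since $\beta>\alpha$. On $|\xi|\ge1$ use Plancherel's theorem.

Part (iii) is the energy estimate for $\Delta_jv$, with $\|[\Delta_j,b\cdot\nabla]v\|_2\lesssim\|\nabla b\|_\infty\|v\|_2$.
\end{proof}

\subsection{Weak solutions}\label{weak}
Take symmetric data with $\theta_0=\sum_j\theta^j_0$, where the $\theta_0^j$ are bounded, symmetric, supported in a fixed ball, and summable in $L^2$. We also allow a force $Fe_d$, with $F\in C_c^\infty$ symmetric. Mollifying the advecting velocity and passing to the limit gives a symmetric admissible Leray--Hopf solution. Here the velocities converge strongly in $L^2_{\rm loc}$ by the Aubin--Lions lemma, so weak limits of transported quantities are transported. The buoyancy term in the energy inequality converges because $\int|x||\theta|$ stays bounded. For the same reasons, limits of such solutions as $F\to0$ in $L^2$ are admissible solutions of \eqref{eq}.

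Transporting $\theta_0^j$ and $|\theta_0^j|$ in the approximation, we obtain $\theta=\sum\theta^j$ and functions $\varpi^j\ge|\theta^j|$. These solve the transport equation weakly, with data $\theta_0^j$ and $|\theta_0^j|$. The $L^s$ norms of $\theta^j$, $\varpi^j$ and $\sum_{j\le n}\theta^j$ never exceed their initial values.

Let $(U,\Theta)$ be a strong unforced solution with the same data, and let $w=u-U$. Testing each equation against the other solution gives the usual relative energy inequality
\begin{equation}\label{relen}
\tfrac12\|w(t)\|_2^2+\int_0^t\|w\|^2_{\dot H^\alpha}\le\int_0^t\Big(\ip{\theta-\Theta+F,w_d}+\|\nabla U\|_\infty\|w\|_2^2\Big).
\end{equation}
Next let $\vartheta$ be one of the $\theta^j$ or a partial sum, with Lipschitz datum, and let $\bar\vartheta$ be the transport of that datum by $U$. Then $\frac{\dd}{\dd t}\ip{\vartheta,\bar\vartheta}=\ip{\vartheta-\bar\vartheta,w\cdot\nabla\bar\vartheta}$ and $\|\vartheta\|_2\le\|\bar\vartheta\|_2$. Hence
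\begin{equation}\label{reltemp}
\|(\vartheta-\bar\vartheta)(t)\|_2\le2\int_0^t\|w\cdot\nabla\bar\vartheta\|_2 .
\end{equation}

\section{Study of the Rayleigh--Taylor operator}\label{RT}
Let $G$ be the multiplier $|\xi'|^2|\xi|^{-2-2\alpha}$, so that $GF$ is the vertical component of $\Lambda^{-2\alpha}\PP(Fe_d)$. Fix a smooth odd function $f(y)$ with $f'>0$ on $(-1,1)$ and $f=1$ on $[1,\infty)$. Let $\gamma>0$ be the norm of $G^{1/2}f'G^{1/2}$ on the functions in $L^2(\R^d)$ that are odd in $y$.

\begin{lem}\label{packet}
There is a symmetric solution $Z(s,x)$, $s\ge0$, of $\partial_sZ=G(f'Z)$ with
\begin{gather*}
\|(1+|x'|)Z\|_{H^7}+\|\partial_sZ\|_{H^7}+\|e^{c|y|}Z\|_2\lesssim(1+s)e^{\gamma s},\\
\partial_y\partial_sZ(s,0)\gtrsim(1+s)^{-1}e^{\gamma s}.
\end{gather*}
\end{lem}
\begin{proof}
At horizontal frequency $|\xi'|=k$, $G$ acts as $G_k=k^2(k^2-\partial_y^2)^{-1-\alpha}$. Its kernel $K_k$ is a positive superposition of Gaussians. It is even, decays exponentially, and $K_k'<0$ on $(0,\infty)$. On odd functions $G_k$ has kernel $K_k(y-\tilde y)-K_k(y+\tilde y)$, which is positive for $y,\tilde y>0$.

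By the Perron--Frobenius theorem, the top eigenvalue $\gamma(k)$ of the compact operator $\sqrt{f'}G_k\sqrt{f'}$ on odd functions is simple, with an eigenfunction positive on $(0,1)$. Both depend smoothly on $k$. We obtain odd solutions $\zeta_k$ of $\gamma(k)\zeta_k=G_k(f'\zeta_k)$. They are smooth, decay exponentially, and satisfy
\[ \gamma(k)\zeta_k'(0)=-2\int_0^\infty K_k'f'\zeta_k\dd y>0 . \]
An odd $F$ supported in $[-1,1]$ has $|\hat F(\xi_d)|\lesssim\min(1,|\xi_d|)\|F\|_2$. Thus $\gamma(k)\lesssim\min(k,k^{-2\alpha})$, and $\gamma=\sup\gamma(k)$ is attained at some $k_*>0$. Take a smooth bump $b\ge0$ near $k_*$ with $b(k_*)>0$, and set
\[ Z(s,x)=\int b(|\xi'|)\,e^{s\gamma(|\xi'|)+i\xi'\cdot x'}\zeta_{|\xi'|}(y)\dd\xi' . \]
The upper bounds follow from Plancherel's theorem. In $\partial_y\partial_sZ(s,0)$ the integrand is nonnegative, and the range $||\xi'|-k_*|\le c/(1+s)$ gives the lower bound.
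\end{proof}

Let $\chi$ be smooth, even and nonincreasing on $[0,\infty)$, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Let $\chi_1$ be smooth, odd and supported in $1\le|y|\le2$, with $\int y\chi_1=1$. The profile of layer $n$ is
\[ P_n(y)=-f(y)\chi(y/\ell^2)+c_n\chi_1(y/\ell^{20}), \]
where $c_n=O(\ell^{-36})$ is chosen so that $\int yP_n=0$. The derivatives of $P_n$ are bounded uniformly in $n$. Moreover $-P_n'=f'$ for $|y|\le\ell^2$, and $-P_n'\le f'+C\ell^{-56}\mathbf 1_{|y|\le2\ell^{20}}$. Put
\[ \B=\B_n=\{|x'|\le4X_n,\ |y|\le\ell_n^{21}\}. \]

\begin{lem}\label{semigroup}
Let $g=-\eta(x')P_n'(y)$, where $0\le\eta\le1$, $\eta=1$ for $|x'|\le X/2$ and $\eta=0$ for $|x'|\ge3X$. Let $\mathcal L=\mathbf 1_\B Gg$, acting on the odd functions in $L^2(\B)$. Then for $0\le s\le\ell^9$,
\[ \|e^{s\mathcal L}\|\le\ell^Ce^{\gamma s},\qquad \|\partial_sZ-G(gZ)\|_{\dot H^\alpha}\le\sigma^{-1}e^{\gamma s}. \]
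\end{lem}
\begin{proof}
The operator $G^{1/2}$ is a contraction from $\dot H^{-\alpha}$ to $L^2$, and from $L^2$ to $\dot H^\alpha$. By Lemma \ref{elem}(i), the self-adjoint operator $\mathcal A=G^{1/2}gG^{1/2}$ satisfies $\mathcal A\le\gamma+C\ell^{-16}$ on odd functions. The first bound follows from the same lemma and the identity
\[ e^{s\mathcal L}=\mathrm{Id}+\mathbf 1_\B G^{1/2}\int_0^se^{s'\mathcal A}\dd s'\;G^{1/2}g . \]
The function $f'-g$ is bounded and supported in $|y|\le2\ell^{20}$. It vanishes unless $|x'|\ge X/2$ or $|y|\ge\ell^2$. So Lemmas \ref{elem}(i) and \ref{packet} bound the second quantity by $\ell^C(X^{-1}+e^{-c\ell^2})e^{\gamma s}$.
\end{proof}

\section{Existence of the strong solution}\label{strong}
\subsection{The layers}
We build velocities $U_n$ on $[0,1]$, starting with $U_0=0$. Given $U_{n-1}$, let $D_n(t)$ be the diagonal matrix solving $\dot D_n=\nabla U_{n-1}(t,0)D_n$, $D_n(0)=\mathrm{Id}$.

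Split $P_n=P_n^++P_n^-$, where $P_n^+(y)=C_0\int_0^y\chi(s/2\ell^{20})\dd s$ and $C_0=\sup_n\|P_n'\|_\infty$. Then $\pm(P_n^\pm)'\ge0$, and these derivatives vanish for $|y|\ge4\ell^{20}$. Define
\begin{gather*}
\bar H_n(t,D_nx)=\chi\big(|x'|/X_nr_n\big),\qquad \bar S^\pm_n(t,D_nx)=P_n^\pm(y/r_n),\\
\bar\theta_n=A_n\bar H_n(\bar S_n^++\bar S_n^-).
\end{gather*}
For a Lipschitz divergence-free field $u$, let $H_n[u]$ and $S_n^+[u]$ be the scalars transported by $u$ which equal $\bar H_n$ and $\bar S_n^+$ \emph{at $t=0$}. Let $S_n^-[u]$ be the one which equals $\bar S_n^-$ \emph{at $t=1$}. Then
\[ \theta_n[u]=A_nH_n[u]\big(S_n^+[u]+S_n^-[u]\big) \]
is also transported by $u$. Finally, set
\[ W_n=\Lambda^{-2\alpha}\PP(\bar\theta_ne_d),\qquad V_n=W_n-e^{-t\Lambda^{2\alpha}}W_n(0). \]
We use the Sobolev index $s_0=200$ and the scaled norm
\[ \|z\|_{(r)}=\sum_{k=0}^7r^{k-1}\|\nabla^kz\|_\infty+r^{-\alpha}\|\nabla z\|_{p_*}. \]

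\begin{prop}\label{quiet}
There are fields $U_n=U_{n-1}+V_n+w_n$ with $U_n(0)=0$ such that $U_n$ and $\Theta_n=\sum_{j\le n}\theta_j[U_n]$ solve \eqref{eq} on $[0,1]$, and
\begin{gather}
\|w_n\|_{L^\infty_tL^2}+\|w_n\|_{L^2_t\dot H^\alpha}+r_n^\alpha\|\theta_n[U_n]-\bar\theta_n\|_{L^\infty_tL^2}\le X_n^{-1/4}r_n^\beta,\label{q1}\\
\sup_t\|V_n+w_n\|_{(r_n)}\le X_n^{-1/9},\qquad \|U_n\|_{L^\infty_t\dot H^{s_0}}\le X_n^2r_n^{1+d/2-s_0}.\label{q2}
\end{gather}
\end{prop}

Assume this up to index $n-1$. Then $\|U_{n-1}\|_{L^\infty_tC^1}$ is as small as we like if $\ell_1$ is large, and $\|U_{n-1}\|_{L^\infty_tH^{s_0}}\le\sigma_n^{o(1)}$. We need two lemmas.

\begin{lem}\label{corr}
Let $v$ be $W_n$ or $V_n$. For $0\le t\le1$ and $0\le s\le s_0$,
\begin{gather*}
\|v\|_{(r)}\le X^{-1/4},\qquad \|v\|_{\dot H^s}+X^{1/2}\|v_d\|_{\dot H^s}\le\sigma^2r^{1+d/2-s},\\
\|\partial_tW_n\|_2+\||x|\nabla v\|_2\le r^{\beta+\alpha-o(1)} .
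\end{gather*}
\end{lem}
\begin{proof}
Use the variable $x/r$, and divide $\bar\theta_n$ by $A_n$ and $v$ by $\sigma r$. Since $P_n$ is odd with zero first moment, for each fixed $k$ the Fourier transform of $\bar\theta_n$ is at most
\[ \ell^CX^{d-1}(1+X|\xi'|)^{-k}|\xi_d|^3(1+|\xi_d|)^{-k}. \]
The symbols producing $v$ and $v_d$ are $O(|\xi'||\xi|^{-1-2\alpha})$ and $O(|\xi'|^2|\xi|^{-2-2\alpha})$. As $\alpha\le1$, integration gives
\[ \|v\|_{C^7}\le\ell^CX^{-1},\qquad\|v\|_{H^{s_0}}\le\ell^CX^{(d-3)/2},\qquad\|v_d\|_{H^{s_0}}\le\ell^CX^{(d-4)/2}. \]
By interpolation $\|\nabla v\|_{p_*}\le\ell^CX^{-1+(d-1)/p_*}\le\ell^CX^{-1/3}$. The last claim is Lemma \ref{elem}(ii), whose proof is unaffected by a factor $e^{-t|\xi|^{2\alpha}}$.
\end{proof}

\begin{lem}\label{geom}
Let $j\le n$ and $u=U_{j-1}+z+\tilde z$, where $z,\tilde z$ are symmetric and divergence-free, $\int_0^1\|z\|_{(r_j)}\lesssim X_j^{-1/9}$ and $\int_0^1\|\nabla\tilde z\|_\infty\lesssim X_{j+1}^{-1/9}$. Let $S$ be any of $H_j$, $S_j^\pm$, $\theta_j/A_j$. In the variable $x/r_j$, the following hold for $0\le t\le1$.
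\begin{enumerate}
\item[(i)] $\theta_j[u]$ is supported in $\frac34\B_j$.
\item[(ii)] The flow of $u$ differs from $D_j$, and $S[u]$ differs from $\bar S$, by at most $X_j^{-1/10}$ in $C^1(2\B_j)$. If $\tilde z=0$, this holds in $C^7(2\B_j)$.
\item[(iii)] $\nabla'S[u]$ and $\nabla'\bar S$ have norm at most $X_j^{-1/10}$ in $L^{p_*}(2\B_j)$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $|u_i|\le\|\nabla u\|_\infty|x_i|$, each coordinate changes along a trajectory by a factor close to $1$. This gives (i).

Let $\tilde z=0$ and write the flow as $D_j\circ\Psi$. Then $\Psi$ is the flow of the pull-back by $D_j$ of $z+U_{j-1}-\nabla U_{j-1}(t,0)x$. On the ball of radius $100X_j$, the rescaled Taylor remainder of $U_{j-1}$ is $O(r_j^{1-o(1)})$ in $C^7$. By Gronwall's inequality and preservation of volume, $\Psi^{\pm1}-\mathrm{Id}$ is $O(X_j^{-1/9})$ in $C^7(4\B_j)$, and so is its gradient in $L^{p_*}(4\B_j)$. Now (ii) and (iii) follow by composition, since $\nabla'\bar S_j^\pm=0$ and $\|\nabla'\bar H_j\|_{L^{p_*}(4\B_j)}\le\ell_j^CX_j^{-1/3}$.

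Adding $\tilde z$ changes the flow in $C^1(4\B_j)$ by at most $r_j^{-C}X_{j+1}^{-1/9}$, which is negligible.
\end{proof}

For such $u$, Lemma \ref{elem}(i) applied to $w_d$ and the Sobolev inequality applied to $w'$ give, in the original variables,
\begin{equation}\label{wgrad}
\|w\cdot\nabla\theta_j[u]\|_2\le\ell_j^C\sigma_jr_j^{-\alpha}\|w\|_{\dot H^\alpha}\qquad\text{for symmetric }w .
\end{equation}
For two such fields $u,\tilde u$, the transport equations for the three factors give
\begin{equation}\label{lip}
\|\theta_j[u]-\theta_j[\tilde u]\|_{L^\infty_tL^2}\le r_j^{-C}\|u-\tilde u\|_{L^1_tL^2}.
\end{equation}

\subsection{Proof of Proposition \ref{quiet}}
Write $\bar U=U_{n-1}+V_n$ and $R_0=Xr^{1+d/2-s_0}$. On symmetric divergence-free fields in $L^2(0,1;H^{s_0})$ we use the norm
\[ \|w\|_*=X^{1/4}r^{-\beta}\|w\|_{L^2_tH^\alpha}+(XR_0)^{-1}\|w\|_{L^2_t\dot H^{s_0}} . \]
Splitting at frequency $X^{1/80}/r$ and using Bernstein's inequality, we find
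\begin{equation}\label{interp}
X^{1/8}\|w\|_{(r)}\lesssim X^{1/4}r^{-\beta}\|w\|_{\dot B^\alpha_{2,\infty}}+(XR_0)^{-1}\|w\|_{\dot H^{s_0}} .
\end{equation}
So if $\|w\|_*\le1$, Lemma \ref{geom} applies to $u=\bar U+w$ for every $j\le n$.

Each $\theta_j[u]$ is a fixed smooth function of the maps sending a particle to its positions at times $0$ and $1$. These maps are transported and have bounded gradients, and their derivatives of order $s_0$ are $O(\|u\|_{L^1_t\dot H^{s_0}})$ in $L^2$. The chain rule and the Gagliardo--Nirenberg inequalities then show that $\Theta[u]=\sum_{j\le n}\theta_j[u]$ satisfies
\begin{equation}\label{tame}
\|\Theta[u]\|_{L^\infty_t\dot H^{s_0}}\le\sigma^2r^{-2\alpha}\big(R_0+\|u\|_{L^1_t\dot H^{s_0}}\big).
\end{equation}

Let $\hat u=\bar U+v$ be the divergence-free solution of the linear problem
\[ \hat u_t+u\cdot\nabla\hat u+\Lambda^{2\alpha}\hat u+\nabla\pi=\Theta[u]e_d,\qquad\hat u(0)=0 . \]
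For fixed $n$, it is bounded in $L^\infty_tH^{s_0}\cap L^2_tH^{s_0+\alpha}$ uniformly over $\|w\|_*\le1$. If $w_i\rightharpoonup w$ in the unit ball, the flows converge locally uniformly, so $\Theta[u_i]\to\Theta[u]$ in $L^2$. By the Aubin--Lions lemma, $\hat u_i\to\hat u$ in $L^2_{\rm loc}$. The source $(u_i-u)\cdot\nabla\hat u$ in the equation for $\hat u_i-\hat u$ is uniformly small at spatial infinity, so the energy estimate gives convergence in $L^2$. Interpolation gives it in $\|\cdot\|_*$.

Thus $w\mapsto v/\max(1,\|v\|_*)$ is a continuous compact map of the unit ball. By Schauder's theorem it has a fixed point, for which $w=\lambda v$ with $0<\lambda\le1$. We will show that $\|v\|_*<1$. Then $\lambda=1$ and $u=\hat u$ solves \eqref{eq}.

\subsubsection*{Estimation of the temperature}
We have $v(0)=0$ and
\begin{equation}\label{veq}
v_t+u\cdot\nabla v+w\cdot\nabla\bar U+\Lambda^{2\alpha}v+\nabla\pi=\sum_{j\le n}\rho_je_d-R,
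\end{equation}
where $R=\partial_tW_n+U_{n-1}\cdot\nabla V_n+V_n\cdot\nabla\bar U$ and $\rho_j=\theta_j[u]-\theta_j^0$. The superscript $0$ means the scalar transported by $U_{n-1}$ if $j<n$, and the barred scalar if $j=n$. Lemma \ref{corr} gives $\|R\|_2\le r^{\beta+\alpha-o(1)}$.

Writing $\delta S=S[u]-S^0$, we have
\begin{gather*}
\rho_j/A_j=\delta H_j\,(S_j^{+,0}+S_j^{-,0})+H_j[u]\,(\delta S_j^++\delta S_j^-),\\
(\partial_t+u\cdot\nabla)\delta S=-(w+z_j)\cdot\nabla S^0 .
\end{gather*}
Here $z_j=V_n$ for $j<n$, and $z_n=V_n+U_{n-1}-\nabla U_{n-1}(t,0)x$. We integrate along trajectories, from $t=0$ for $\delta H_j$ and $\delta S_j^+$, and from $t=1$ for $\delta S_j^-$. This splits $\rho_j=\rho_j^w+\rho_j^z$ into the parts driven by $w$ and by $z_j$. Both are odd in $y$, and only trajectories contained in $r_j\B_j$ contribute.

For $j<n$ we have $\|\rho_j^z\|_2\le r_j^{-C}\|V_n\|_{L^\infty_tL^2}\le r^{\beta+\alpha-o(1)}$. For $j=n$, horizontal velocities only meet $\nabla'\bar H_n=O(1/Xr)$, so Lemma \ref{corr} gives $\|\rho_n^z\|_2\le\sigma^CX^{-1/2}r^{\beta-\alpha}$. With Lemma \ref{elem}(i),
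\begin{equation}\label{rhoz}
\sum_j\|\rho_j^z\|_{\dot H^{-\alpha}}+\|R\|_2\le\sigma^CX^{-1/2}r^\beta .
\end{equation}
Arguing as for \eqref{wgrad}, we also have
\begin{equation}\label{rhow}
\|\rho_j^w\|_{L^\infty_tL^2}\le\sigma_j^2r_j^{-\alpha}\|w\|_{L^2_t\dot H^\alpha}.
\end{equation}

This bound is too large to be absorbed, but the main part of $\rho_j^w$ has a good sign. Let $\mu(t)=1/(D_n)_{dd}$, so that $1/(D_j)_{dd}=\mu+O(X_j^{-1/9})$ for all $j\le n$. On a trajectory with initial height $y_0$, the quantities
\[ g_j^\pm=\pm A_jr_j^{-1}H_j[u]\,(P_j^\pm)'(y_0/r_j) \]
are constant and nonnegative. By Lemma \ref{geom}(ii) and (iii), along trajectories
\[ \rho_j^w(t)=-g_j^+\int_0^t\mu w_d\dd s-g_j^-\int_t^1\mu w_d\dd s+\tilde\rho_j(t), \]
where $\|\tilde\rho_j\|_{\dot H^{-\alpha}}\le\sigma_j^2X_j^{-1/10}\|w\|_{L^2_t\dot H^\alpha}$. We multiply by $\mu v_d$ and integrate in time and over the Lagrangian labels. Since $w=\lambda v$,
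\begin{equation}\label{sign}
\int_0^1\mu\ip{\rho_j^w-\tilde\rho_j,v_d}\dd t=-\frac\lambda2\int(g_j^++g_j^-)\Big(\int_0^1\mu v_d\dd t\Big)^2\le0 .
\end{equation}

\subsubsection*{Estimation of the energy}
Test \eqref{veq} with $\mu v$ and use \eqref{rhoz} and \eqref{sign}. The quantities $\|\mu'\|_\infty$, $\|\nabla\bar U\|_\infty$ and $\sum_j\sigma_j^2X_j^{-1/10}$ are small. So, with $\delta_0\to0$ as $\ell_1\to\infty$,
\[ \|v\|^2_{L^2_t\dot H^\alpha}\le\delta_0\|v\|^2_{L^2_tH^\alpha}+\sigma^CX^{-1/2}r^\beta\|v\|_{L^2_tH^\alpha}. \]
For low frequencies we use Duhamel's formula, with the transport terms in divergence form. By \eqref{rhow}, $\|\rho_j^w\|_1\le r_j^{d/2-\alpha-o(1)}\|w\|_{L^2_t\dot H^\alpha}$, and $d/2>\alpha$. Also $u$ and $\bar U$ are small in $L^2_tL^\infty$. Hence
\[ \|\Pi_1v\|_{L^\infty_tL^2}\le\delta_0\|v\|_{L^2_tH^\alpha}+\sigma^CX^{-1/2}r^\beta . \]
Together these give $\|v\|_{L^2_tH^\alpha}\le\sigma^CX^{-1/2}r^\beta$. By \eqref{rhoz} and \eqref{rhow}, $\sum\rho_j$ obeys a bound of the same form in $L^\infty_t\dot H^{-\alpha}$. The ordinary energy estimate for \eqref{veq}, followed by Lemma \ref{elem}(iii), now yields
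\begin{equation}\label{low}
\|v\|_{L^2_tH^\alpha}+\|v\|_{L^\infty_tL^2}+\|v\|_{L^\infty_t\dot B^\alpha_{2,\infty}}+r^\alpha\|\rho_n\|_{L^\infty_tL^2}\le\sigma^CX^{-1/2}r^\beta .
\end{equation}

\subsubsection*{Estimation of the highest derivatives}
Let $R_1=R_0+\|\hat u\|_{L^\infty_t\dot H^{s_0}}$. We have $\|\bar U\|_{\dot H^{s_0}}\le R_0$ and $u=(1-\lambda)\bar U+\lambda\hat u$, so $\|u\|_{\dot H^{s_0}}\le R_1$. By \eqref{low}, $\|\nabla\hat u\|_\infty\lesssim XR_1/R_0$. Also $\lambda\|\nabla\hat u\|_\infty\le1+\|\nabla u\|_\infty$. Therefore
\[ \|\nabla\hat u\|_\infty\|u\|_{\dot H^{s_0}}\lesssim(X+\|\nabla u\|_\infty)R_1 . \]
Let $K=\sigma^{2/\alpha}/r$. The standard commutator estimate and \eqref{tame} give
\[ \frac{\dd}{\dd t}\|\hat u\|^2_{\dot H^{s_0}}+K^{2\alpha}\|\hat u\|^2_{\dot H^{s_0}}\lesssim K^{2\alpha}\|\Pi_K\hat u\|^2_{\dot H^{s_0}}+\big(\sigma^2r^{-2\alpha}+\|\nabla u\|_\infty\big)R_1^2 . \]
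By \eqref{low}, $\|\Pi_K\hat u\|_{\dot H^{s_0}}\le\sigma^CR_0$. Since $\|\nabla u\|_{L^2_tL^\infty}\le1$, integration gives $R_1^2\lesssim\sigma^CR_0^2+\sigma^{-2}R_1^2$. Thus $R_1\le\sigma^CR_0$.

For large $M$ we conclude that $\|v\|_*\le\sigma^CX^{-1/4}<1$. Set $w_n=v$. Then \eqref{q1} and \eqref{q2} follow from \eqref{low}, \eqref{interp} and Lemma \ref{corr}. \qed

\subsection{Passage to the limit}\label{limit}
By Proposition \ref{quiet} and Lemma \ref{corr}, $U_n\to U$ in $L^\infty_t(L^2\cap C^1)\cap L^2_t\dot H^\alpha$. Put $\Theta^j=\theta_j[U]$ and $\Theta=\sum_j\Theta^j$. Lemma \ref{geom} applies to $U$ for every $j$, so for $1\le s\le\infty$,
\begin{equation}\label{sizes}
\|\Theta^j\|_s+r_j\|\nabla\Theta^j\|_s\le r_j^{1-2\alpha+d/s-o(1)} .
\end{equation}
The same bound holds for $\theta_j[U_n]$, $n\ge j$. For $s=2$ the exponent is $\beta-\alpha-o(1)>0$, so \eqref{lip} gives $\Theta_n\to\Theta$ in $L^\infty_tL^2$. Thus $(U,\Theta)$ is a strong solution with $U(0)=0$. By \eqref{sizes}, $\theta_0:=\Theta(0)$ lies in $W^{1,p}$ for every $p<d/(2\alpha)$. For fixed $p$, its norm tends to zero as $\ell_1\to\infty$.

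\section{A Priori Estimates for the Adjoint System}\label{adjoint}
Fix $t_0\in[0,1)$ and $n$ with $t_0+2\ell_n^9/\sigma_n\le1$. Let $\tilde r=(D_n)_{dd}(t_0)\,r_n$ and $\tilde\sigma=A_n\tilde r^{2\alpha-1}$. These equal $r_n$ and $\sigma_n$ up to factors close to $1$. The \emph{units of layer $n$} are $x/\tilde r$, $\tilde\sigma(t-t_0)$, $u/(\tilde\sigma\tilde r)$ and $\theta/A_n$. In these units the momentum equation becomes
\[ \eps(u_t+u\cdot\nabla u)+\Lambda^{2\alpha}u+\nabla\pi=\theta e_d,\qquad\eps=\tilde\sigma\tilde r^{2\alpha}. \]
Note that $\eps$ is smaller than any fixed power of $1/X$.

We work in these units for $0\le t\le\ell^9$. Write $\theta_n=\theta_n[U_n]$, and let $D$ be $D_n$ normalised to equal $\mathrm{Id}$ at the new time origin. Then $g=-\partial_y\bar\theta_n(0)$ is as in Lemma \ref{semigroup}. By \eqref{q2} and Lemma \ref{geom}, $\theta_n(t)$ is supported in $D(t)\B$, $|D-\mathrm{Id}|\lesssim\ell^9/\sigma$, and
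\begin{equation}\label{coef}
\begin{split}
&\|\nabla U_n\|_{C^6}+\|U_n-\dot DD^{-1}x\|_{L^\infty(2\B)}+\eps^{-1}\|\nabla(\Theta_n-\theta_n)\|_{C^5}\\
&\qquad+\|\theta_n(t,D\,\cdot)-\bar\theta_n(0)\|_{C^7}+\|\nabla'\theta_n\|_{p_*}\lesssim\sigma^{-1}.
\end{split}
\end{equation}
For the third term we used that, in the original variables, the $k$th derivatives of the earlier layers are at most $\sigma^{o(1)}r^{1-k}$ for $1\le k\le6$.

For $T\le\ell^9$ we consider the adjoint of the linearisation at $(U_n,\Theta_n)$:
\begin{equation}\label{adj}
\begin{aligned}
-\eps\big(\phi_t+U_n\cdot\nabla\phi-(\nabla U_n)^T\phi\big)+\Lambda^{2\alpha}\phi+\nabla\pi&=-\zeta\nabla\Theta_n,\qquad\nabla\cdot\phi=0,\\
-(\zeta_t+U_n\cdot\nabla\zeta)&=\phi_d .
\end{aligned}
\end{equation}
It is solved backwards from symmetric data $(\phi_T,\zeta_T)$ at time $T$. We write $s=T-t$ and $\|\zeta\|_\X=\eps^{1/2}\|\zeta\|_2+\|\Lambda^\alpha\zeta\|_{H^5}$.

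\begin{prop}\label{adjprop}
If $\|\phi_T\|_{H^5}+\|\zeta_T\|_\X\lesssim1$, then for $0\le t\le T$,
\begin{equation}\label{adjup}
\eps^{1/2}\|\phi\|_2+\|\nabla\phi\|_{C^1}+\|\nabla\zeta\|_{L^2\cap L^\infty}\le\ell^Ce^{\gamma s}.
\end{equation}
If $\phi_T=0$ and $\zeta_T=Z(0,D(T)^{-1}\cdot)$, then moreover
\begin{equation}\label{adjlow}
\partial_y\phi_d(t,0)\ge\ell^{-10}e^{\gamma s}\qquad\text{for }s\ge1 .
\end{equation}
\end{prop}
\begin{proof}
Put $\tilde\zeta=\zeta(t,D\,\cdot)$, and define
\[ \N_0(s)=1+\sup_{[0,s]}\|\tilde\zeta\|_{L^2(\B)},\qquad \N(s)=\N_0(s)+\sup_{[0,s]}\big(\eps^{1/2}\|\zeta\|_2+\|\nabla\zeta\|_{H^4}\big). \]
Time norms below are over $[0,s]$. By \eqref{coef}, Lemma \ref{elem}(i) and $L^{q'}\hookrightarrow\dot H^{-\alpha}$,
\begin{equation}\label{src}
\|\zeta\partial_y\theta_n\|_{\dot H^{-\alpha}}+\sigma\|\zeta\nabla'\theta_n\|_{\dot H^{-\alpha}}\le\ell^C\N_0,\qquad\|\zeta\nabla\theta_n\|_{H^5}\lesssim\N .
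\end{equation}
The $H^5$ energy estimate for $\phi$ therefore gives
\begin{equation}\label{phiH5}
\eps^{1/2}\|\phi\|_{L^\infty_sH^5}+\|\Lambda^\alpha\phi\|_{L^2_sH^5}\le\ell^C\N .
\end{equation}

\subsubsection*{Removal of the inertia}
Write $\phi=\phi^0+\phi^1$, where $\phi^0=-\Lambda^{-2\alpha}\PP(\zeta\nabla\theta_n)$. By symmetry $\zeta\nabla\theta_n$ has mean zero. The equations for $\zeta$ and $\theta_n$, with \eqref{phiH5}, give $\|\partial_t(\zeta\nabla\theta_n)\|_{L^2_sL^2}\le X^C\N$. Since $|U_n|\le|x|$, Lemma \ref{elem}(ii) yields
\[ \|\phi^0\|_{L^\infty_sL^2}+\|\phi^0_t+U_n\cdot\nabla\phi^0\|_{L^2_sL^2}\le X^C\N . \]
Consequently
\begin{equation}\label{phi1}
\partial_s\phi^1-U_n\cdot\nabla\phi^1+\eps^{-1}\Lambda^{2\alpha}\phi^1+\nabla\pi=F_1+F_2,
\end{equation}
where $\|\phi^1|_{s=0}\|_2+\|F_1\|_{L^2_sL^2}\le X^C\N$. The term $F_2=-(\nabla U_n)^T\phi-\eps^{-1}\zeta\nabla(\Theta_n-\theta_n)$ satisfies $\|F_2\|_2\le\ell^C\sigma^{-1}\eps^{-1/2}\N$. The energy estimate gives
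\begin{equation}\label{phi1en}
\eps^{1/2}\big(\|\phi^1\|_{L^\infty_sL^2}+\|\phi\|_{L^\infty_sL^2}\big)+\|\phi^1\|_{L^2_s\dot H^\alpha}\le\sigma^{-1/2}\N .
\end{equation}
Interpolating between $\dot H^\alpha$ and \eqref{phiH5}, we obtain
\[ \|\nabla\phi\|_{L^1_sH^4}\le\ell^C(\N_0+\sigma^{-1/2}\N)^{\alpha/5}\N^{1-\alpha/5}. \]
We insert this and \eqref{phi1en} in the transport estimates for $\zeta$. Young's inequality then gives $\N\le\ell^C\N_0$.

\subsubsection*{The upper bound}
Conjugating $G$ by $D$ changes its symbol by $O(|D-\mathrm{Id}||\xi|^{-2\alpha})$. So \eqref{coef} and \eqref{src} imply
\begin{equation}\label{model}
\|\phi^0_d(t,D\,\cdot)-G(g\tilde\zeta)\|_{\dot H^\alpha}\le\sigma^{-1/2}\N .
\end{equation}
On $\B$, the transport term remaining in the equation for $\tilde\zeta$ is $O(\sigma^{-1}|\nabla\tilde\zeta|)$. With \eqref{phi1en} and Lemma \ref{elem}(i), we find that on $\B$
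\[ \partial_s\tilde\zeta=\mathcal L\tilde\zeta+F_3,\qquad\|F_3\|_{L^2_sL^2(\B)}\le\sigma^{-1/3}\N(s). \]
Apply Duhamel's formula and Lemma \ref{semigroup}, cutting the time integral into unit intervals. We get
\[ e^{-\gamma s}\N(s)\le\ell^C+\ell^C\sigma^{-1/3}\sup_{s'\le s}e^{-\gamma s'}\N(s'), \]
and hence $\N\le\ell^Ce^{\gamma s}$. Next we apply Lemma \ref{elem}(iii), with $\kappa=1/\eps$, to the derivatives of $\phi$ of order at most $5$. By \eqref{src} and \eqref{phiH5},
\begin{equation}\label{blocks}
\|\Delta_j\phi\|_2+\|\Delta_j\phi^0\|_2\le\ell^C\N\min(2^{-2\alpha j},2^{-5j}).
\end{equation}
Since $2\alpha<1+d/2$, Bernstein's inequality gives \eqref{adjup}.

\subsubsection*{The lower bound}
For $s\ge1$, Lemma \ref{elem}(iii) applied to \eqref{phi1} gives $\|\Delta_j\phi^1\|_2\le\eps^{1/3}(2^{-\alpha j}+2^{-2\alpha j})\N$. Using \eqref{blocks} for large $j$, we obtain $\|\nabla\phi^1\|_\infty\le\eps^c\N$.

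For the special data, Lemma \ref{semigroup} and Duhamel's formula give $\|\tilde\zeta-Z\|_{L^2(\B)}\le\sigma^{-1/4}e^{\gamma s}$. By \eqref{model}, the function $\phi_d^0(t,D\,\cdot)-\partial_sZ$ is then at most $\sigma^{-1/5}e^{\gamma s}$ in $\dot H^\alpha$. It is at most $\ell^Ce^{\gamma s}$ in $\dot H^5$, so its gradient is at most $\sigma^{-c}e^{\gamma s}$ in $L^\infty$. Now \eqref{adjlow} follows from Lemma \ref{packet}.
\end{proof}

\section{Transfer of the instability between scales}\label{transfer}
In the units of layer $n$ we write
\[ h=r_{n+1}/\tilde r,\qquad\sigma_+=\sigma_{n+1},\qquad X_+=X_{n+1},\qquad m_*=\sigma_+^{-2}h^{2\beta}. \]
The number $1/\eps$ and all the factors in the change of units are $\sigma_+^{o(1)}$. Also $X_+=h^{-o(1)}$ and $m_*\ge e^{-C\ell^8}$.

Fix a symmetric $\psi_0\in C_c^\infty$ with $\int y\psi_0=1$. For large $N$, let $F_N$ be the function which equals $m_*h^{-d-1}\psi_0(x/h)$ in the units of layer $N$. Let $(u,\theta)$ be a solution on $[t_0,1]$ as in Section \ref{weak}, with force $F_Ne_d$ and data $U(t_0)$, $\sum_j\Theta^j(t_0)$. We say that layer $n$ is \emph{triggered} if, in the original variables,
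\[ \int_{t_0}^{t_0+2\ell_n^9/\sigma_n}\|u-U\|_{\dot H^\alpha}^2\dd t\ge\sigma_n^{-1}r_n^{2\beta}. \]

\begin{prop}\label{step}
Let $n\le N$ and $t_0+2\ell_n^9/\sigma_n\le1$. Suppose that either $n=N$ or layer $n+1$ is triggered. Then layer $n$ is triggered. Moreover, in the units of layer $n$, there is $T\le\ell^9$ with
\begin{equation}\label{obs}
\ip{(\theta-\Theta)(T),\,Z(0,D(T)^{-1}\cdot)}\ge\sigma^{-1}.
\end{equation}
\end{prop}
\begin{proof}
We use the units of layer $n$, with $0\le t\le\ell^9$. Set
\begin{gather*}
w=u-U,\qquad\rho=\sum_{j\le n}(\theta^j-\Theta^j),\qquad\tau=\theta^{n+1}-\Theta^{n+1},\\
F=F_N+\sum_{j\ge n+2}(\theta^j-\Theta^j),\qquad z=U-U_n,\qquad\rho^*=\sum_{j\le n}\Theta^j-\Theta_n .
\end{gather*}
The quantities to be estimated are
\begin{gather*}
\D(t)=\int_0^t\|w\|^2_{\dot H^\alpha},\qquad E(t)^2=\D(t)+\sup_{[0,t]}\eps\|w\|_2^2,\\
Y(t)=\sup_{[0,t]}\big(\|\rho\|_{\X^*}+\eps\|w\|_{H^{-5}}\big),\qquad m(t)=\int y\tau\dd x+m_*\mathbf 1_{n=N},\\
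I(t)=m_*e^{\gamma t}+\int_0^te^{\gamma(t-t')}|m(t')|\dd t' .
\end{gather*}
By the equations, $Y$ is continuous, and $Y(0)=0$. The dissipation in the original variables is $\tilde\sigma\tilde r^{2\beta}\D$. So if $n<N$, the hypothesis gives $\D(1)\ge2m_*$.

We collect the bounds provided by Section \ref{strong}. By \eqref{sizes}, $F-\mathbf 1_{n=N}F_N$ is $O(h^{10\beta})$ in $L^1\cap L^2$, and
\begin{equation}\label{inner}
\|\varpi^{n+1}\|_s\le h^{1-2\alpha+d/s-o(1)},\quad\|\tau\|_{\dot H^{-\alpha}}\le h^{\beta-o(1)},\quad\|F\|_{\dot H^{-\alpha}}\lesssim\sigma_+^{-2}h^\beta .
\end{equation}
Write $W=W_{n+1}$. By Proposition \ref{quiet}, Lemma \ref{corr} and \eqref{lip},
\begin{equation}\label{flat}
\begin{gathered}
\|z\|_2+\|\rho^*\|_2+h^\alpha\|\Theta^{n+1}-\bar\theta_{n+1}\|_2+\|z_d\|_{L^2_t\dot H^\alpha}+\|W_d\|_{\dot H^\alpha}\le X_+^{-1/5}h^\beta,\\
\|z\|_{L^2_t\dot H^\alpha}\le h^{\beta-o(1)},\qquad\|\nabla z\|_{p_*}+\|\nabla W\|_{p_*}\le X_+^{-1/10}h^\alpha .
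\end{gathered}
\end{equation}
The gradient of $\sum_{j<n}\Theta^j$ is $O(\eps/\sigma)$, and that of $\Theta^n$ is $O(1)$. Hence \eqref{reltemp} and \eqref{wgrad} give
\begin{equation}\label{L2}
\|\rho\|_2\le\ell^C\D^{1/2}+\eps^{1/2}E,\qquad\|\rho\|_2\lesssim\|w\|_{L^1_tL^2},\qquad\|\tau\|_2\le\sigma_+^2h^{-\alpha}\D^{1/2}.
\end{equation}

\subsubsection*{Estimation of the energy}
Splitting $w_d$ at a frequency $K\ge1$,
\[ |\ip{\rho,w_d}|\lesssim Y\big(\eps^{1/2}\|w\|_2+K^5\|w\|_{\dot H^\alpha}\big)+K^{-\alpha}\|\rho\|_2\|w\|_{\dot H^\alpha}. \]
By \eqref{L2}, the time integral of this is at most $\ell^C(K^5YE+K^{-\alpha}E^2)$. Take $K$ to be a large power of $\ell$. Then \eqref{relen}, \eqref{inner} and $\|\nabla U\|_\infty\lesssim\sigma^{-1}$ give
\begin{equation}\label{E}
E+\|\rho\|_2+\Big(\int_0^t|\ip{\rho,w_d}|\Big)^{1/2}\le h^{\beta-o(1)}+\ell^CY .
\end{equation}

\subsubsection*{Estimation of the quadratic terms}
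Define
\begin{align*}
Q(t)&=\int_0^t\Big(|\ip{\rho,w_d}|+\eps\|w\|_2^2+\eps\|z\|_2^2+\big\|(|\rho|+|\rho^*|)(|w|+|z|)\big\|_{L^1+L^2}\Big),\\
J(t)&=\int|x|^2\big(\varpi^{n+1}+|\Theta^{n+1}|\big)\dd x .
\end{align*}
We claim that
\begin{equation}\label{Q}
Q+J\le\ell^CY^2+\sigma^{-1}(Y+m_*).
\end{equation}
Suppose first that $Y\ge h^{5\beta/6}$. We estimate the last product in $Q$ by $L^2\times L^q$, and \eqref{flat} and \eqref{E} give $Q\le\ell^CY^2$.

Suppose instead that $Y\le h^{5\beta/6}$. We use $\|w\|_2\lesssim K^5\eps^{-1}Y+K^{-\alpha}\|w\|_{\dot H^\alpha}$ with $K=h^{-\beta/20}$. By \eqref{L2} and \eqref{E},
\[ \|w\|_{L^2_tL^2}+\|\rho\|_{L^\infty_tL^2}\le h^{-\beta/3}Y+h^{\beta+c}. \]
Estimating every product by $L^2\times L^2$, we obtain $Q\le\ell^C(h^{\beta/6}Y+X_+^{-2/5}h^{2\beta})$. This is also acceptable.

For $J$, test the equation for $\varpi=\varpi^{n+1}$ with cut-off versions of $|x|^2$:
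\[ \frac{\dd}{\dd t}\int|x|^2\varpi\lesssim\sigma^{-1}\!\int|x|^2\varpi+\Big(\int|x|^2\varpi\Big)^{1/2}\|\varpi\|^{1/2}_{d/(2\alpha)}\|w\|_q . \]
By \eqref{inner} and \eqref{E}, $J\le h^{1-o(1)}(h^{2\beta}+Y^2)$, which completes the proof of \eqref{Q}. The Cauchy--Schwarz inequality also gives
\begin{equation}\label{mup}
|m|\le h^{\beta-o(1)}(h^\beta+Y).
\end{equation}

\subsubsection*{The sign of the moment}
Let $\E$ denote any quantity of the form $\ell^CY^2+C\sigma^{-1/2}(Y+I)$. We claim that
\begin{equation}\label{mlow}
m(t)\ge m(0)+\tfrac12\D(t)-\E(t)\ge m_*\mathbf 1_{t\ge1}-\E(t).
\end{equation}
The second inequality holds because either $m(0)=m_*$, or $m(0)=0$ and $\D(1)\ge2m_*$. For the first, the transport equations give
\[ m(t)-m(0)=\int_0^t\Big(\ip{\tau,w_d}+\ip{\tau,(U_n)_d}+\ip{\Theta^{n+1},w_d}+\ip{\tau,z_d}\Big). \]

By \eqref{relen}, \eqref{inner} and \eqref{Q}, the first term contributes at least $\frac34\D-\E$. Since $(U_n)_d$ is odd in $y$, Taylor's formula bounds the second integrand by $C\sigma^{-1}(|m|+m_*+J)$. Its integral is at most $\E$.

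In the third term we replace $\Theta^{n+1}$ by $\bar\theta_{n+1}$. By \eqref{flat} and Lemma \ref{elem}(i), this costs $X_+^{-1/6}h^\beta\D^{1/2}$. Now $\ip{\bar\theta_{n+1},w_d}=\ip{\Lambda^{2\alpha}W,w}$, so testing the equation for $w$ with $W$ gives
\begin{align*}
\int_0^t\ip{\bar\theta_{n+1},w_d}={}&\int_0^t\ip{\tau+\rho+F,W_d}-\eps\ip{w,W}(t)\\
&+\eps\int_0^t\Big(\ip{w,W_t+U\cdot\nabla W-(\nabla U)^TW}+\ip{w\otimes w,\nabla W}\Big).
\end{align*}
By Lemma \ref{corr}, \eqref{inner}, \eqref{flat} and \eqref{E}, all terms other than $\int\ip{\tau,W_d}$ add up to at most $h^{\beta+\alpha-o(1)}(h^\beta+Y)+Q+\sigma^{-1}m_*\le\E$.

It remains to bound $\int\ip{\tau,\psi}$, where $\psi=z_d+W_d$. Fix $t$, and let $\psi^{t'}$ be the backward transport of $\psi(t)$ by $U$. Then
\[ \ip{\tau,\psi}(t)=\int_0^t\Big(-\ip{w\cdot\nabla\Theta^{n+1},\psi^{t'}}+\ip{\tau w,\nabla\psi^{t'}}\Big)\dd t' . \]
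The first pairing only involves the values of $\psi(t)$ on the support of $\Theta^{n+1}(t)$. We bound it by \eqref{wgrad} and Lemma \ref{elem}(i). We bound the second by $C\|\tau\|_2\|w\|_q\|\nabla\psi(t)\|_{p_*}$. Using \eqref{flat} and \eqref{L2},
\[ \int_0^t|\ip{\tau,\psi}|\le\sigma_+^3\big(X_+^{-1/5}h^\beta\D^{1/2}+X_+^{-1/10}\D\big). \]
For large $M$, Young's inequality bounds this and the earlier error $X_+^{-1/6}h^\beta\D^{1/2}$ by $\frac14\D+\sigma^{-1}m_*$ in total. This proves \eqref{mlow}.

\subsubsection*{Duality}
Let $(\phi,\zeta)$ solve \eqref{adj}. Pair it with the equations for $(w+z,\rho+\rho^*)$ and for $(z,\rho^*)$, which are the differences of our two solutions from $(U_n,\Theta_n)$, and subtract. The linear terms cancel, and
\begin{align*}
\frac{\dd}{\dd t}\big(\eps\ip{w,\phi}+\ip{\rho,\zeta}\big)={}&\ip{\tau+F,\phi_d}+\eps\ip{(w+z)\otimes(w+z)-z\otimes z,\nabla\phi}\\
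&+\ip{(\rho+\rho^*)(w+z)-\rho^*z,\nabla\zeta}.
\end{align*}
Since $\phi_d$ is odd in $y$, we have $\phi_d=y\,\partial_y\phi_d(t,0)+O(\|\nabla^2\phi\|_\infty|x|^2)$. We use this against $\tau$, and against $F_N$ if $n=N$. For data as in Proposition \ref{adjprop}, \eqref{adjup} and \eqref{Q} give
\begin{equation}\label{dual}
\begin{split}
\eps\ip{w(T),\phi_T}+\ip{\rho(T),\zeta_T}={}&\int_0^Tm(t)\,\partial_y\phi_d(t,0)\dd t\\
&+O\Big(\ell^C\sup_{t\le T}e^{\gamma(T-t)}\E(t)\Big).
\end{split}
\end{equation}
Taking the supremum over the data, and noting that $e^{-\gamma t}I$ is nondecreasing, we get
\[ Y(T)\le\ell^CI(T)+\ell^C\sup_{t\le T}e^{\gamma(T-t)}\E(t)\qquad\text{for all }T\le\ell^9 . \]

From now on, let $T$ be the first time at which $I=\sigma^{-1/2}$. It exists and is less than $\ell^9$, because $I\ge m_*e^{\gamma t}$ and $m_*\ge e^{-C\ell^8}$. A continuity argument in the last inequality shows that
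\[ Y\le\ell^CI\qquad\text{and}\qquad\E\le\sigma^{-1/3}I\qquad\text{on }[0,T]. \]
By \eqref{mup}, $|m|\le h^{\beta/2}$ on this interval. Hence $T>3$, and the times $t\in[T-1,T]$ contribute negligibly to $I(T)$ and to \eqref{dual}.

By \eqref{mlow}, the negative part of $m$ is at most $\E$, and its positive part satisfies $m_*\le m^++\E$ on $[1,2]$. It follows that
\[ \int_0^{T-1}e^{\gamma(T-t)}m^+\dd t\gtrsim I(T),\qquad\int_0^Te^{\gamma(T-t)}m^-\dd t\le\sigma^{-1/4}I(T). \]
Now use the special data of Proposition \ref{adjprop} in \eqref{dual}. By \eqref{adjlow} and \eqref{adjup},
\[ \ip{\rho(T),\,Z(0,D(T)^{-1}\cdot)}\ge\ell^{-11}\sigma^{-1/2}. \]
Since $\|\theta-\Theta-\rho\|_2\le h^{\beta-\alpha-o(1)}$, this proves \eqref{obs}. It also gives $\|\rho(T)\|_2\gtrsim\ell^{-11}\sigma^{-1/2}$, so $\D(T)\ge\ell^{-C}\sigma^{-1}$ by \eqref{L2} and \eqref{E}. In the original variables the dissipation is at least $\ell^{-C}r^{2\beta}\ge\sigma^{-1}r^{2\beta}$. Thus layer $n$ is triggered.
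\end{proof}

\section{Uniqueness at the critical exponent}\label{uniq}
\begin{proof}[Proof of Theorem \ref{sharp}]
Let $(U,\Theta)$ be strong, let $(u,\theta)$ be admissible, and put $w=u-U$. No symmetry is assumed here. Since $U$ is Lipschitz, $\nabla\Theta\in L^\infty_tL^{d/(2\alpha)}$, and so $\|w\cdot\nabla\Theta\|_{q'}\lesssim\|w\|_q$.

If $\Phi(a,b)$ is a product of smooth compactly supported functions of $a$ and of $b$, then Definition \ref{def} and the chain rule give
\[ (\partial_t+u\cdot\nabla)\int\Phi(a,\Theta)\dd\nu(a)=w\cdot\nabla\Theta\int\partial_b\Phi(a,\Theta)\dd\nu(a). \]
By linearity and approximation, this extends to smooth truncations of $|a-b|^{q'}$. Admissibility and $\theta_0\in L^1\cap L^2$ show that $\Omega^{q'}=\iint|a-\Theta|^{q'}\dd\nu\dd x$ is bounded in time. Removing the truncation and using H\"older's inequality, we get $\Omega(t)^{q'}\lesssim\int_0^t\Omega^{q'-1}\|w\|_q$. With Jensen's inequality,
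\[ \|(\theta-\Theta)(t)\|_{q'}\le\Omega(t)\lesssim\int_0^t\|w\|_{\dot H^\alpha}. \]
The buoyancy term in \eqref{relen} is therefore at most $Ct\int_0^t\|w\|^2_{\dot H^\alpha}$. For small $t$ it is absorbed, and Gronwall's inequality gives $w=0$ and $\nu=\delta_\Theta$. The argument can be repeated with a fixed time step.
\end{proof}

\section{Non-uniqueness of solutions}\label{nonuniq}
\begin{proof}[Proof of Theorem \ref{main}]
The datum, the strong solution and their smallness were obtained in Section \ref{limit}. They do not depend on $t_0$.

Fix $t_0\in[0,1)$, and choose $n_0$ with $t_0+2\ell_{n_0}^9/\sigma_{n_0}\le1$. For $N\ge n_0$, let $(u^{(N)},\theta^{(N)})$ be the solution of Section \ref{transfer} with force $F_Ne_d$. By Proposition \ref{step} and downward induction from $n=N$, it satisfies \eqref{obs} for every $n_0\le n\le N$.

We have $\|F_N\|_2\le r_{N+1}^{\beta-\alpha-o(1)}\to0$. By Section \ref{weak}, a subsequence converges to an admissible Leray--Hopf solution $(u,\theta)$ of the unforced system on $[t_0,1]$, with data $(U,\Theta)(t_0)$. The temperatures converge weakly in $L^2$, uniformly in time.

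Fix $n\ge n_0$. The lower bound in \eqref{obs} does not depend on $N$, and the test function depends continuously on $T$ in $L^2$. Passing to a further subsequence along which the times $T$ converge, we find that \eqref{obs} holds for $\theta$. Hence
\[ \theta(t_n)\ne\Theta(t_n)\qquad\text{for some }t_n\in\big(t_0,\,t_0+2\ell_n^9/\sigma_n\big], \]
and $t_n\to t_0$. The velocities also differ on $[t_0,t_n]$, because transport by the Lipschitz field $U$ has unique solutions.

Finally, extend $(u,\theta)$ by $(U,\Theta)$ on $[0,t_0]$. This is an admissible Leray--Hopf solution with data $(0,\theta_0)$ which leaves the strong solution exactly at time $t_0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo. Non-uniqueness of Leray solutions of the forced Navier--Stokes equations. \emph{Ann. of Math.} 196 (2022).
\bibitem{AC} D. Albritton, M. Colombo. Non-uniqueness of Leray solutions to the hypodissipative Navier--Stokes equations in two dimensions. \emph{Comm. Math. Phys.} 402 (2023).
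\bibitem{BCD} H. Bahouri, J.-Y. Chemin, R. Danchin. \emph{Fourier Analysis and Nonlinear Partial Differential Equations}. Springer, 2011.
\bibitem{BGS} C. Bardos, Y. Guo, W. Strauss. Stable and unstable ideal plane flows. \emph{Chinese Ann. Math. Ser. B} 23 (2002).
\bibitem{CY} Z. Chen, Z. Yin. Sharp non-uniqueness for the Boussinesq equation with fractional dissipation. arXiv:2511.22023.
\bibitem{Choi} H. Choi. Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity. arXiv:2610.37653.
\bibitem{Cobb} D. Cobb. On the well-posedness of a fractional Stokes-transport system. arXiv:2301.10511.
\bibitem{CP} M. P. Coiculescu, S. Palasek. Non-uniqueness of smooth solutions of the Navier--Stokes equations from critical data. arXiv:2503.14699.
\bibitem{CDD} M. Colombo, C. De Lellis, L. De Rosa. Ill-posedness of Leray solutions for the hypodissipative Navier--Stokes equations. \emph{Comm. Math. Phys.} 362 (2018).
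\bibitem{CM} D. C\'ordoba, L. Mart\'inez-Zoroa. Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source. arXiv:2410.22920.
\bibitem{DP} R. Danchin, M. Paicu. Les th\'eor\`emes de Leray et de Fujita--Kato pour le syst\`eme de Boussinesq partiellement visqueux. \emph{Bull. Soc. Math. France} 136 (2008).
\bibitem{DL} R. J. DiPerna, P.-L. Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} 98 (1989).
\bibitem{GG} F. Gancedo, E. Garc\'ia-Ju\'arez. Global regularity for 2D Boussinesq temperature patches with no diffusion. \emph{Ann. PDE} 3 (2017).
\bibitem{HKR} T. Hmidi, S. Keraani, F. Rousset. Global well-posedness for a Boussinesq--Navier--Stokes system with critical dissipation. \emph{J. Differential Equations} 249 (2010).
\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song, W. Zhang. A viscous cascade construction of nonunique Leray--Hopf solutions to the unforced 3D Navier--Stokes equations. arXiv:2611.06117.
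\bibitem{HWY} T. Y. Hou, Y. Wang, C. Yang. Nonuniqueness of Leray--Hopf solutions to the unforced incompressible 3D Navier--Stokes equation. arXiv:2509.25116.
\bibitem{HG} H. J. Hwang, Y. Guo. On the dynamical Rayleigh--Taylor instability. \emph{Arch. Ration. Mech. Anal.} 167 (2003).
\bibitem{JS} H. Jia, V. \v Sver\'ak. Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space? \emph{J. Funct. Anal.} 268 (2015).
\bibitem{KMS} C. Khor, C. Miao, X. Su. Nonuniqueness of Leray--Hopf solutions to the forced fractional Navier--Stokes equations in three dimensions, up to the J. L. Lions exponent. arXiv:2306.06358.
\bibitem{KX} C. Khor, X. Xu. Temperature patches for the subcritical Boussinesq--Navier--Stokes system with no diffusion. arXiv:2007.14578.
\bibitem{LL} J.-M. Lasry, P.-L. Lions. Mean field games. \emph{Jpn. J. Math.} 2 (2007).
\bibitem{L} E. N. Lorenz. The predictability of a flow which possesses many scales of motion. \emph{Tellus} 21 (1969).
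\bibitem{MS} A. Mecherbet, F. Sueur. A few remarks on the transport-Stokes system. \emph{Ann. H. Lebesgue} 7 (2024).
\bibitem{V} M. Vishik. Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, I and II. arXiv:1805.09426, arXiv:1805.09440.
\end{thebibliography}
\end{document}
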